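\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\Crys}{\text{-}\mathbf{Crys}}
\newcommand{\Mir}{\mathbf{Mir}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\act}{\mathbin{\triangleleft}}

\begin{document}

\title{Mirror-Symmetric Crystals and Branching Rules for Symmetric Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
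By taking fixed points of the interval reversal on tensor products of crystals, we construct a module category over the category of $\g$-crystals, for any semisimple Lie algebra $\g$ with a diagram involution. For simply laced $\g$ and any symmetric subgroup $K$, we show that it categorifies tensor products of $\g$-modules with representations of $K$ or of a double cover of $K$. This gives a Littlewood--Richardson rule in which a multiplicity is the number of mirror-symmetric components of a triple tensor product of crystals. We deduce cancellation-free restriction rules for all symmetric pairs of simply connected groups, including $(E_6,F_4)$ and $(F_4,\mathrm{Spin}_9)$. We also classify the fiber functors of subexponential growth on $\g$-crystals, and show that the only branching rules given by monoidal functors of crystals are those for Levi subgroups.
\end{abstract}

\maketitle
\tableofcontents

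\section{Introduction}

Kashiwara's crystals turn two problems of representation theory into counting problems, uniformly in the Lie type. Tensor product multiplicities count components of tensor products of crystals. Multiplicities for restriction to a Levi subgroup count the components which remain after deleting edges of some colors (\cite{K1}, \cite{Li}). Both rules are categorical: the first is the monoidal structure of the category $\g\Crys$, and the second is a monoidal functor.

The next case is restriction from a semisimple group $G$ to the fixed points $K$ of an involution. Here positive rules have been found one family at a time. For $\mathrm{Sp}_{2n}\subset\mathrm{SL}_{2n}$ there is the rule of Sundaram (\cite{Su}), and the path rule conjectured by Naito and Sagaki (\cite{NS}) and proved by Schumann and Torres (\cite{ST}). For orthogonal subgroups, see \cite{JK}. Watanabe has developed crystal bases for several families of quantum symmetric pairs (\cite{W1}, \cite{W2}). We are not aware of an earlier rule which treats the classical and exceptional pairs together.

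A third piece of structure on $\g\Crys$ is the commutor of Henriques and Kamnitzer (\cite{HK}). Alqady and Stroi\'nski (\cite{AS}) identify $\mathfrak{sl}_2\Crys$ with the Cauchy completion of a Temperley--Lieb category at $q=0$; see \cite{AHT} for presentations in other types. They show that the interval reversals defined by the commutor act on summands by reflecting cap diagrams. They also begin the study of fiber functors at $q=0$, modelled on the classification of module categories over quantum $\mathrm{SL}_2$ in \cite{EO}.

In this article we show that the fixed points of this reflection form a module category, in every Lie type, and that this module category computes branching to symmetric subgroups. Let $\sigma$ be an automorphism of the Dynkin diagram with $\sigma^2=1$. Every crystal $B$ has a mirror image $B^\dagger$, obtained by reversing its arrows and recoloring them according to $-w_0\sigma$. If $\sigma\nu=\nu$, then $B_\nu$ is its own mirror image, so reversing the factors is an involution of $B^\dagger\otimes B_\nu\otimes B$. We put
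\[
B_\nu\act B=\text{the union of the components of }B^\dagger\otimes B_\nu\otimes B\text{ preserved by this involution.}
\]
Although $B$ occurs twice, this operation is additive in $B$, and defines an action of $\g\Crys$ (Proposition~\ref{prop:module}). Our main results describe this action.
\begin{enumerate}
\item\label{i1} Let $\g$ be simply laced and let $\fk$ be the fixed subalgebra of any involution of $\g$. We define a class of irreducible $\fk$-modules $Z$, closed under tensoring with $\g$-modules, and explicit weights $\nu(Z)$. In Theorem~\ref{thm:main} we prove that
\[
B_{\nu(Z)}\act B_\lambda\;\cong\;\bigsqcup_{Z'}\,[Z\otimes V_\lambda:Z']\;B_{\nu(Z')},
\]
and that a constituent $Z'$ is determined by $\nu(Z')$.
\item\label{i2} In Corollary~\ref{cor:pinned} and Theorem~\ref{thm:levi}, we deduce restriction rules for
\begin{gather*}
(\mathrm{SL}_{2n},\mathrm{Sp}_{2n}),\quad(\mathrm{Spin}_{n+1},\mathrm{Spin}_{n}),\quad(\mathrm{Sp}_{2n},\mathrm{Sp}_{2k}\times\mathrm{Sp}_{2n-2k}),\\
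(E_6,F_4),\quad(F_4,\mathrm{Spin}_9),
\end{gather*}
valid for all highest weights. These are all the symmetric pairs with $G$ simple and both groups simply connected.
\end{enumerate}
When $K$ is not simply connected, the modules in \eqref{i1} may be representations of a double cover of $K$. This happens for the subalgebra $\mathfrak{so}_{16}$ of $E_8$. In such a case we decompose $Z\otimes V_\lambda$ for those modules, but we do not obtain a positive rule for the restriction of $V_\lambda$ itself.

One may ask whether these rules could come from monoidal functors, as in the Levi case. We show that they cannot.
\begin{enumerate}\setcounter{enumi}{2}
\item In Theorem~\ref{thm:fiber}, we show that every fiber functor of subexponential growth on $\g\Crys$ is a twist of the forgetful functor by a bicharacter of the weight lattice.
\item In Theorem~\ref{thm:functors}, we show that a monoidal functor between categories of crystals which preserves cardinalities acts on objects as restriction to a Levi subgroup.
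\end{enumerate}

We count symmetric components by computing the trace of an operator which permutes a basis. This method goes back to Stembridge's work on self-evacuating tableaux (\cite{Ste}). It has been applied to the rotation of invariant tensors in \cite{FK} and \cite{We}, and to diagram automorphisms in \cite{HS}. The relation between the crystal commutor and its quantum counterpart is the subject of \cite{KT}. In type $A$, the numbers we obtain for $\sigma=1$ are those of the domino rule of Carr\'e and Leclerc (\cite{CL}, see also \cite{vL}), and for $\sigma\neq1$ a precursor is the count of symplectic invariants by involutions in \cite{BR}. For classical groups, Lecouvey (\cite{Le}) expressed the coefficients of plethysms with power sums as branching multiplicities. The identity used in the proof of Theorem~\ref{thm:main} is of the same kind.

The article is organized as follows. Section~\ref{sec:prelim} collects the facts we use about crystals, twining characters and involutions. In Section~\ref{sec:mirror} we construct the module category and compute its structure constants. Section~\ref{sec:branching} contains the branching rules. In Section~\ref{sec:fiber} we study fiber functors and monoidal functors.

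\section{Preliminaries}\label{sec:prelim}

\subsection{$\g$-Crystals}

Let $G$ be a simply connected complex semisimple group, with Lie algebra $\g$, maximal torus $T$, root system $\Phi$ and Weyl group $W$. We write $\alpha_i$ and $\omega_i$, for $i\in I$, for the simple roots and fundamental weights, and $Q\subseteq\Lambda$ for the root and weight lattices. The symbols $\Lambda_+$, $\rho$ and $w_0$ have their usual meaning. For $\lambda\in\Lambda_+$, let $V_\lambda$ be the irreducible module of highest weight $\lambda$, and let $B_\lambda$ be its crystal, with highest element $b_\lambda$.

By a crystal we mean a finite disjoint union of crystals $B_\lambda$. As in \cite{AS}, the operator $e_i$ acts on the first factor of $a\otimes b$ if $\phi_i(a)\geq\varepsilon_i(b)$, and $f_i$ acts on the first factor if $\phi_i(a)>\varepsilon_i(b)$. Otherwise they act on the second factor. Two consequences are:
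\begin{itemize}
\item[(C1)] The highest elements of $B_\lambda\otimes B$ are the $b_\lambda\otimes b$ with $\varepsilon_i(b)\leq\langle\lambda,\alpha_i^\vee\rangle$ for all $i$.
\item[(C2)] The set $B_\mu\otimes b_\lambda$ lies in the \emph{Cartan component} $B_{\mu+\lambda}\subseteq B_\mu\otimes B_\lambda$.
\end{itemize}
We will also use the following fact, see \cite[Section~8]{K2}.
\begin{itemize}
\item[(C3)] If $a$ is a highest element and $b$ is a lowest element, then the highest weight of the component containing $a\otimes b$ is $W$-conjugate to $\wt(a\otimes b)$.
\end{itemize}

Fix a field $\Bbbk$. The category $\g\Crys$ has crystals as objects. Its morphisms $B\to B'$ are the linear maps $\Bbbk B\to\Bbbk B'$ spanned by the isomorphisms from a component of $B$ to a component of $B'$, extended by zero. It is semisimple and monoidal.

\subsection{Twining Characters}\label{sec:twining}

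Let $\sigma$ be an automorphism of the Dynkin diagram with $\sigma^2=1$. The case $\sigma=1$ is allowed. We use the same letter for its action on $\Lambda$, and for the automorphisms of $\g$ and $G$ permuting the Chevalley generators. Let $E=(\Lambda\otimes\mathbb R)^\sigma$, and let $\pi=\frac12(1+\sigma):\Lambda\to E$. The centralizer $W^\sigma$ of $\sigma$ in $W$ acts on $E$ as a reflection group. For $y\in E$ put
\[
a_y=\sum_{w\in W^\sigma}\on{det}_E(w)\,e^{wy}.
\]
The elements $a_{\nu+\rho}$, for $\nu\in\Lambda_+^\sigma$, are linearly independent.

For $\nu\in\Lambda_+^\sigma$, let $\sigma_\nu$ be the linear automorphism of $V_\nu$ which fixes the highest weight vector and satisfies $\sigma_\nu(gv)=\sigma(g)\sigma_\nu(v)$. Jantzen's twining formula (\cite{Ja}, see also \cite{KLP}) states that, as functions of $t\in T$,
\begin{equation}\label{eq:twining}
\on{tr}(t\sigma_\nu\,|\,V_\nu)=a_{\nu+\rho}(t)/a_\rho(t).
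\end{equation}

We recall some standard facts about folding, see \cite{Stb}. Call a root \emph{special} if it has the form $\gamma+\sigma\gamma$ with $\gamma\in\Phi$. Special roots occur only in factors of type $A_{2n}$ on which $\sigma$ acts non-trivially. The set
\[
\Sigma=\{\pi(\alpha)\;|\;\alpha\in\Phi\text{ is not special}\}
\]
is a reduced root system in $E$, with simple roots $\pi(\alpha_i)$, Weyl group $W^\sigma$ and root lattice $\pi(Q)$. The coroot of $\pi(\alpha)$ is $\alpha^\vee$ if $\sigma\alpha=\alpha$. Otherwise it is $\alpha^\vee+\sigma\alpha^\vee$ or twice this element. If $\sigma\alpha=\alpha$, then $\sigma$ acts on the root space $\g_\alpha$ by $-1$ when $\alpha$ is special, and by $1$ when it is not.

For $y\in E$, let $\Sigma_y=\{\beta\in\Sigma\;|\;\langle y,\beta^\vee\rangle\in\mathbb Z\}$. This root system depends only on the coset $y+\pi(\Lambda)$. By \cite[Theorem~3.4]{Hu}, its Weyl group is
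\begin{equation}\label{eq:integral}
W(\Sigma_y)=\{w\in W^\sigma\;|\;wy-y\in\pi(Q)\}.
\end{equation}

\subsection{Symmetric Subalgebras}\label{sec:symmetric}

In this subsection $\g$ is simply laced. For $x\in\frac12\Lambda^\sigma$, there is then an element $s_x$ of the adjoint torus with $\alpha(s_x)=(-1)^{\langle2x,\alpha^\vee\rangle}$ for all $\alpha\in\Phi$. It is fixed by $\sigma$, so $\theta_x=\on{Ad}(s_x)\circ\sigma$ satisfies $\theta_x^2=1$. Every involution of $\g$ is conjugate to one of this form, for a suitable $\sigma$ and $x$, see \cite[Chapter~X, \S5]{He}. The fixed subalgebra $\fk_x$ of $\theta_x$ is reductive, with Cartan subalgebra $\on{Lie}(T)^\sigma$. We identify restriction of weights to this subalgebra with $\pi$.

\begin{lemma}\label{lem:roots}
The root system of $\fk_x$ is $\Sigma_x$.
\end{lemma}

\begin{proof}
If $\sigma\alpha\neq\alpha$, then $\theta_x$ exchanges $\g_\alpha$ and $\g_{\sigma\alpha}$, so $\pi(\alpha)$ is a root of $\fk_x$. It lies in $\Sigma_x$, since $\langle x,\alpha^\vee+\sigma\alpha^\vee\rangle=\langle 2x,\alpha^\vee\rangle$ is an integer. If $\alpha=\gamma+\sigma\gamma$ is special, then $\alpha(s_x)=\gamma(s_x)^2=1$, so $\theta_x$ acts on $\g_\alpha$ by $-1$. If $\alpha$ is fixed by $\sigma$ and not special, then $\theta_x$ acts on $\g_\alpha$ by $\alpha(s_x)$, which equals $1$ exactly when $\langle x,\alpha^\vee\rangle\in\mathbb Z$.
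\end{proof}

\section{The Category of Mirror-Symmetric Crystals}\label{sec:mirror}

In this section $\g$ is any semisimple Lie algebra. Put $\tau=-w_0\sigma$. This is again an automorphism of the Dynkin diagram, and $\tau^2=1$.

\subsection{The Module Structure}

\begin{definition}
The \emph{mirror image} $B^\dagger$ of a crystal $B$ is the set $B$ with the structure
\[
e_i^\dagger=f_{\tau(i)},\qquad f_i^\dagger=e_{\tau(i)},\qquad \wt^\dagger=-\tau\circ\wt.
\]
\end{definition}

We have $B^{\dagger\dagger}=B$ and $B_\lambda^\dagger\cong B_{\sigma\lambda}$. By the tensor product rule, exchanging the factors identifies $(B\otimes B')^\dagger$ with $B'^\dagger\otimes B^\dagger$.

\begin{definition}
Let $\Mir_\sigma$ be the full subcategory of $\g\Crys$ consisting of the crystals all of whose components have highest weights in $\Lambda_+^\sigma$.
\end{definition}

A connected crystal has no non-trivial automorphisms. Hence for $X\in\Mir_\sigma$ there is a unique isomorphism of crystals $\iota_X:X\to X^\dagger$ preserving each component, and it is an involution of the set $X$. For any crystal $B$, the map
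\begin{equation}\label{eq:iota}
\iota(a\otimes c\otimes b)=b\otimes\iota_X(c)\otimes a
\end{equation}
is an isomorphism from $B^\dagger\otimes X\otimes B$ to its mirror image. In particular, it permutes the components.

\begin{definition}\label{def:action}
A component of $B^\dagger\otimes X\otimes B$ is \emph{symmetric} if it is preserved by $\iota$. We denote by $X\act B$ the union of the symmetric components.
\end{definition}

Concretely, the component with highest element $u$ is symmetric if and only if applying raising operators to $\iota(u)$ for as long as possible gives back $u$.

\begin{proposition}\label{prop:module}
The operation $\act$ makes $\Mir_\sigma$ a right module category over $\g\Crys$, whose associativity constraints are isomorphisms of crystals.
\end{proposition}

\begin{proof}
A symmetric component is isomorphic to its mirror image. So $X\act B$ lies in $\Mir_\sigma$, and $\iota_{X\act B}$ is the restriction of \eqref{eq:iota}. The operation clearly preserves disjoint unions in $X$. It also preserves them in $B$: if $B=B'\sqcup B''$, then $\iota$ exchanges $B'^\dagger\otimes X\otimes B''$ and $B''^\dagger\otimes X\otimes B'$, so neither contains a symmetric component. Isomorphisms of crystals $g:X\to X'$ and $h:B\to B'$ induce the isomorphism $h\otimes g\otimes h:X\act B\to X'\act B'$. Applying this to components and extending bilinearly, we obtain a functor.

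Consider the crystal
\[
(B\otimes B')^\dagger\otimes X\otimes(B\otimes B')=B'^\dagger\otimes(B^\dagger\otimes X\otimes B)\otimes B'.
\]
Each of its components $C$ lies in $B'^\dagger\otimes D\otimes B'$ for a unique component $D$ of $B^\dagger\otimes X\otimes B$, and then $\iota(C)$ lies in $B'^\dagger\otimes\iota(D)\otimes B'$. Thus $D$ is symmetric whenever $C$ is. It follows that $X\act(B\otimes B')$ and $(X\act B)\act B'$ are the same subset of the five-fold product. This identification is natural. The pentagon commutes because all of its vertices are the same subset of a seven-fold product and all of its edges are the identity. The unit axiom is immediate.
\end{proof}

\subsection{Relation to the Commutor}

Let $\sigma=1$. Then $\Mir_\sigma$ contains all crystals, and $\iota_X$ is the involution $\xi$ used in \cite{HK} to define the commutor. The interval reversal on $B\otimes X\otimes B$ is
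\[
s_{1,3}(a\otimes c\otimes b)=\xi\big(\xi(b)\otimes\xi(c)\otimes\xi(a)\big).
\]
If we identify $B^\dagger$ with $B$ using $\xi$, then $\iota=\xi\circ s_{1,3}$. Since $\xi$ preserves every component, the symmetric components are exactly those preserved by $s_{1,3}$.

\begin{example}
Let $\g=\mathfrak{sl}_2$. By \cite{AS}, the components of $B_1^{\otimes n}$ are indexed by cap diagrams, and the interval reversal reflects these diagrams. So the components of $B_\nu\act B_1^{\otimes n}$ are indexed by the left-right symmetric cap diagrams on $2n+\nu$ strands in which no cap joins two of the middle $\nu$ strands. In particular,
\[
B_0\act B_1\cong B_0\sqcup B_2,\qquad B_1\act B_1\cong B_3,\qquad B_\nu\act B_1\cong B_{\nu-2}\sqcup B_{\nu+2}\quad(\nu\geq2).
\]
The odd weights give the Clebsch--Gordan rule for $\mathrm{SL}_2$. The even weights give the rule for tensoring the characters in $\frac12+\mathbb Z$ of a double cover of the torus, taken up to sign.
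\end{example}

\subsection{Counting Symmetric Components}

For $\lambda\in\Lambda_+$ and $\nu,\nu'\in\Lambda_+^\sigma$, let $n_{\nu,\lambda}^{\nu'}$ be the number of components of $B_\nu\act B_\lambda$ of highest weight $\nu'$. We write $V[\mu]$ for a weight space.

\begin{theorem}\label{thm:trace}
There are signs, depending on $\nu$, $\lambda$ and $\nu'$, such that
\[
a_{\nu+\rho}\cdot\sum_{\mu\in\Lambda}\dim V_\lambda[\mu]\;e^{\mu+\sigma\mu}\;=\;\sum_{\nu'\in\Lambda_+^\sigma}\pm\, n_{\nu,\lambda}^{\nu'}\;a_{\nu'+\rho}.
\]
\end{theorem}

\begin{proof}
We lift $\iota$ to the quantum group, and compute one trace at $q=0$ and at $q=1$.

\textit{The lift.} Consider $U_q(\g)$ over $\mathbb C(q)$, with the coproduct
\[
\Delta(E_i)=E_i\otimes K_i^{-1}+1\otimes E_i,\qquad\Delta(F_i)=F_i\otimes1+K_i\otimes F_i.
\]
The assignments $E_i\mapsto F_{\tau(i)}$, $F_i\mapsto E_{\tau(i)}$, $K_i\mapsto K_{\tau(i)}^{-1}$ define an algebra involution $\varphi$ which reverses the coproduct. For a module $V$, let $V^\dagger$ be its twist by $\varphi$. The flip is an isomorphism $(V\otimes V')^\dagger\cong V'^\dagger\otimes V^\dagger$. A crystal basis of $V$ with crystal $B$ is also a crystal basis of $V^\dagger$, with crystal $B^\dagger$.

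We keep the notation $V_\lambda$ for quantum modules. For $\nu\in\Lambda_+^\sigma$, there is an isomorphism $j_\nu:V_\nu\to V_\nu^\dagger$ which permutes the canonical basis (\cite[Proposition~21.1.2]{Lu}). Its square is a module automorphism permuting this basis, so $j_\nu^2=1$. On $M=V_\lambda^\dagger\otimes V_\nu\otimes V_\lambda$, the formula
\[
\iota(a\otimes c\otimes b)=b\otimes j_\nu(c)\otimes a
\]
therefore defines an isomorphism $M\to M^\dagger$ with $\iota^2=1$. For $\nu'\in\Lambda_+^\sigma$ we obtain an involution
\[
\Theta_{\nu'}:h\longmapsto\iota\circ h\circ j_{\nu'}\qquad\text{of the space}\qquad H_{\nu'}=\on{Hom}_{U_q(\g)}(V_{\nu'},M).
\]
Its trace is an integer, so it can be computed after specializing any lattice which it preserves.

\textit{The trace at $q=0$.} The maps in $H_{\nu'}$ which respect the crystal lattices form a lattice over the local ring at $q=0$, and $\Theta_{\nu'}$ preserves it. By the uniqueness of crystal bases (\cite{K1}), its reduction modulo $q$ has a basis consisting of the embeddings of crystals $B_{\nu'}\to B_\lambda^\dagger\otimes B_\nu\otimes B_\lambda$. The involution $\Theta_{\nu'}$ sends the embedding with image $C$ to the embedding with image $\iota(C)$. Hence
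\begin{equation}\label{eq:fixed}
\on{tr}\Theta_{\nu'}=n_{\nu,\lambda}^{\nu'}.
\end{equation}

\textit{The trace at $q=1$.} Now take the lattices spanned by canonical bases, and by their tensor products, over the local ring at $q=1$. The maps in $H_{\nu'}$ which respect them again form a lattice preserved by $\Theta_{\nu'}$. Its reduction embeds in the classical space $\on{Hom}_G(V_{\nu'},M)$, and the two have the same dimension. Thus \eqref{eq:fixed} holds for classical modules, with which we work from now on.

The automorphism $\varphi\sigma$ of $G$ preserves $T$ and acts on $\Lambda$ as $-\tau\sigma=w_0$, so it is inner. Write $\varphi=\on{Ad}(n)\circ\sigma$ with $n\in G$. Since $\varphi^2=1$, the element $z=n\sigma(n)$ is central. By Schur's lemma, $n^{-1}j_\nu=c_\nu\sigma_\nu$ for a scalar $c_\nu$. The equation $j_\nu^2=1$ says that $c_\nu^2z$ acts trivially on $V_\nu$, so $c_\nu$ is a root of unity.

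The operator $S=n^{-1}\circ\iota$ on $M$ satisfies $S(gm)=\sigma(g)S(m)$. We compute $\on{tr}(tS)$ for $t\in T$ in two ways. First, in terms of the untwisted actions on the factors,
\[
tS(a\otimes c\otimes b)=\varphi(tn^{-1})\,b\;\otimes\;c_\nu\,t\sigma_\nu(c)\;\otimes\;tn^{-1}a.
\]
An operator $a\otimes b\mapsto Pb\otimes P'a$ has trace $\on{tr}(PP')$, and
\[
\varphi(tn^{-1})\cdot tn^{-1}=z^{-1}\cdot n\,\sigma(t)\,t\,n^{-1}.
\]
So there is a root of unity $\zeta$, independent of $t$, with
\begin{equation}\label{eq:first}
\on{tr}(tS\,|\,M)=\zeta\cdot\on{tr}(t\sigma_\nu\,|\,V_\nu)\cdot\on{tr}(t\sigma(t)\,|\,V_\lambda).
\end{equation}
Second, $S$ permutes the isotypic components of $M$ according to $\sigma$, so only those with $\nu'\in\Lambda_+^\sigma$ contribute to the trace. On such a component $H_{\nu'}\otimes V_{\nu'}$, it is the tensor product of $\sigma_{\nu'}$ with the operator
\[
h\longmapsto S\,h\,\sigma_{\nu'}^{-1}=c_{\nu'}\,n^{-1}(\iota\,h\,j_{\nu'})\,n=c_{\nu'}\,\Theta_{\nu'}(h).
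\]
The last equality holds because $\iota hj_{\nu'}$ commutes with $G$. By \eqref{eq:fixed},
\begin{equation}\label{eq:second}
\on{tr}(tS\,|\,M)=\sum_{\nu'\in\Lambda_+^\sigma}c_{\nu'}\,n_{\nu,\lambda}^{\nu'}\,\on{tr}(t\sigma_{\nu'}\,|\,V_{\nu'}).
\end{equation}
Comparing \eqref{eq:first} with \eqref{eq:second} and using \eqref{eq:twining}, we get the claimed identity with the roots of unity $c_{\nu'}/\zeta$ in place of the signs. Its left-hand side has integer coefficients, so these are signs whenever $n_{\nu,\lambda}^{\nu'}\neq0$.
\end{proof}

\section{Branching Rules for Symmetric Pairs}\label{sec:branching}

In this section $\g$ is simply laced.

\subsection{The Littlewood--Richardson Rule}

Fix $x\in\frac12\Lambda^\sigma$ and write $\fk=\fk_x$. By Section~\ref{sec:symmetric}, this covers all symmetric subalgebras of $\g$. We take the positive roots of $\fk$ to be those elements of $\Sigma_x$ which are positive in $\Sigma$, and let $\rho_\fk$ be half their sum.

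\begin{definition}
Let $\mathcal K_x$ be the set of isomorphism classes of irreducible finite-dimensional $\fk$-modules whose highest weight lies in $x-\rho_\fk+\pi(\Lambda)$. For $Z\in\mathcal K_x$, let $y_Z\in x+\pi(\Lambda)$ be the sum of $\rho_\fk$ and the highest weight of $Z$.
\end{definition}

By Lemma~\ref{lem:roots}, all weights in $x+\pi(\Lambda)$ are integral for $\fk$, so $\mathcal K_x$ is non-empty. If $Z\in\mathcal K_x$, then every constituent $Z'$ of $Z\otimes V_\lambda$ lies in $\mathcal K_x$ and satisfies
\begin{equation}\label{eq:coset}
y_{Z'}\in y_Z+\pi(\lambda)+\pi(Q).
\end{equation}

The weight $y_Z$ is regular for the whole root system $\Sigma$. Indeed, $\langle y_Z,\beta^\vee\rangle$ is a non-zero integer if $\beta\in\Sigma_x$, and is not an integer otherwise. Since $2y_Z\in\Lambda^\sigma$, the following definition makes sense.

\begin{definition}
For $Z\in\mathcal K_x$, let $\nu(Z)\in\Lambda_+^\sigma$ be the unique weight such that $\nu(Z)+\rho$ is $W^\sigma$-conjugate to $2y_Z$.
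\end{definition}

Every $\nu\in\Lambda_+^\sigma$ arises in this way: take $x=\frac12(\nu+\rho)$ and $y_Z=x$. So the next theorem describes the whole module category $\Mir_\sigma$.

\begin{theorem}\label{thm:main}
Let $Z\in\mathcal K_x$ and $\lambda\in\Lambda_+$. The map $Z'\mapsto\nu(Z')$ is injective on the modules $Z'\in\mathcal K_x$ satisfying \eqref{eq:coset}, and
\[
B_{\nu(Z)}\act B_\lambda\;\cong\;\bigsqcup_{Z'\in\mathcal K_x}[Z\otimes V_\lambda:Z']\;B_{\nu(Z')}.
\]
Thus, for $Z'$ satisfying \eqref{eq:coset}, the multiplicity of $Z'$ in $Z\otimes V_\lambda$ is the number of symmetric components of $B_\lambda^\dagger\otimes B_{\nu(Z)}\otimes B_\lambda$ of highest weight $\nu(Z')$.
\end{theorem}

\begin{proof}
Let $W_\fk=W(\Sigma_x)$, the Weyl group of $\fk$. Suppose that $Z'$ and $Z''$ satisfy \eqref{eq:coset} and that $\nu(Z')=\nu(Z'')$. Then $y_{Z''}=wy_{Z'}$ for some $w\in W^\sigma$, and $wy_{Z'}-y_{Z'}\in\pi(Q)$. By \eqref{eq:integral}, $w$ lies in $W_\fk$. Both weights are dominant for $\fk$, so they are equal. This proves injectivity.

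Let $a^\fk_y=\sum_{w\in W_\fk}\on{det}_E(w)e^{wy}$. Weyl's character formula for $\fk$ gives
\[
a^\fk_{y_Z}\cdot\sum_\mu\dim V_\lambda[\mu]\,e^{\pi(\mu)}=\sum_{Z'}[Z\otimes V_\lambda:Z']\,a^\fk_{y_{Z'}}.
\]
The second factor on the left is $W^\sigma$-invariant. Apply $\sum_{w\in W^\sigma/W_\fk}\on{det}_E(w)\,w$ to both sides, and then double all exponents. The result is
\[
a_{2y_Z}\cdot\sum_\mu\dim V_\lambda[\mu]\,e^{\mu+\sigma\mu}=\sum_{Z'}[Z\otimes V_\lambda:Z']\,a_{2y_{Z'}}.
\]
Here $a_{2y_Z}=\pm a_{\nu(Z)+\rho}$, and similarly for $Z'$. By injectivity, no two terms on the right involve the same element $a_{\nu'+\rho}$. The claim follows by comparing absolute values of coefficients with Theorem~\ref{thm:trace}.
\end{proof}

\begin{corollary}
There is a semisimple module category over $\g\Crys$ with simple objects indexed by $\mathcal K_x$, whose structure constants are the multiplicities $[Z\otimes V_\lambda:Z']$ and whose associativity constraints are permutation matrices.
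\end{corollary}

\begin{proof}
Label each component of $B_{\nu(Z)}\act B_\lambda$ by the module $Z'$ which Theorem~\ref{thm:main} assigns to it. The label is determined by the highest weight of the component and the coset \eqref{eq:coset}. The bijections of Proposition~\ref{prop:module} preserve both, since all components of $B_\lambda\otimes B_{\lambda'}$ have highest weights in $\lambda+\lambda'+Q$.
\end{proof}

\subsection{Fixed Points of Diagram Involutions}\label{sec:pinned}

Suppose that there are no special roots, and take $x=0$. Then $K=G^\sigma$ has root system $\Sigma$ and fundamental weights $\pi(\omega_i)$. So $K$ is simply connected, and $\mathcal K_0$ consists of all irreducible $K$-modules. Let $Z_\mu$ be the one of highest weight $\mu$, and put $\mu_i=\langle\mu,\pi(\alpha_i)^\vee\rangle$. Then $\nu(Z_\mu)=2\mu+2\rho_\fk-\rho$, that is,
\[
\nu(\mu):=\nu(Z_\mu)=\sum_{\sigma(i)=i}(2\mu_i+1)\,\omega_i+\sum_{\sigma(i)\neq i}\mu_i\,\omega_i.
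\]
The weight $\nu(0)$ is half the sum of the positive roots fixed by $\sigma$. Since $\mu\mapsto\nu(\mu)$ is injective, Theorem~\ref{thm:main} for the trivial module $Z_0$ gives the following.

\begin{corollary}\label{cor:pinned}
The multiplicity of $Z_\mu$ in the restriction of $V_\lambda$ to $K$ is the number of symmetric components of $B_\lambda^\dagger\otimes B_{\nu(0)}\otimes B_\lambda$ of highest weight $\nu(\mu)$. This applies to the pairs $(\mathrm{SL}_{2n},\mathrm{Sp}_{2n})$, $(\mathrm{Spin}_{2n+2},\mathrm{Spin}_{2n+1})$ and $(E_6,F_4)$.
\end{corollary}

\begin{example}
For $(\mathrm{SL}_4,\mathrm{Sp}_4)$ we have $\tau=1$ and $\nu(0)=\omega_2$. Let $\lambda=\omega_1$. The elements of $B_\lambda^\dagger\otimes B_{\omega_2}\otimes B_\lambda$ are triples $(a,C,b)$, where $a,b\in\{1,2,3,4\}$ and $C$ is a two-element subset. The involution $\iota$ exchanges $a$ and $b$ and replaces $C$ by its complement. The highest elements are
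\[
(4,12,1),\quad(4,12,3),\quad(4,14,1),\quad(4,12,4),\quad(4,14,2),
\]
of weights $\omega_1+\omega_2+\omega_3$, $2\omega_3$, $2\omega_1$, $\omega_2$ and $\omega_2$. The second and third components are exchanged by $\iota$. So are the last two, because raising $\iota(4,12,4)=(4,34,4)$ leads to $(4,14,2)$. Only the first is symmetric, as expected, since $V_{\omega_1}$ stays irreducible.
\end{example}

\subsection{Restriction to Levi Subgroups}

The remaining pairs of simply connected groups are not simply laced. We reach them by letting $K$ play the role of the larger group.

Let $J\subseteq I$ be stable under $\tau$, and let $L$ be the derived group of the corresponding Levi subgroup. We define mirror images for $L$ using $\tau|_J$. This corresponds to the diagram involution $\sigma_J=-w_0^J\tau$ of $J$, where $w_0^J$ is the longest element for $J$. A \emph{$J$-component} of a crystal is a connected component for the operators $e_i,f_i$ with $i\in J$. For $X\in\Mir_\sigma$, let $R(X)$ be the union of the $J$-components preserved by $\iota_X$. It is an object of the category $\Mir_{\sigma_J}$ for $L$.

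\begin{lemma}\label{lem:res}
For $X\in\Mir_\sigma$ and any crystal $B$, we have $R(X\act B)=R(X)\act B|_L$.
\end{lemma}

\begin{proof}
A $J$-component of $B^\dagger\otimes X\otimes B$ which is preserved by $\iota$ lies in a symmetric component. It also lies in $B^\dagger\otimes D\otimes B$ for a $J$-component $D$ of $X$ preserved by $\iota_X$. So both sides are the union of all $J$-components preserved by $\iota$.
\end{proof}

We apply this in the following cases, with the Bourbaki numbering and with $\sigma\neq1$.
\[
\begin{array}{c|c|c|c|c}
G&I\setminus J&L&K=G^\sigma&K_L=L^{\sigma_J}\\\hline
\mathrm{SL}_{2n}&\{2k\}&\mathrm{SL}_{2k}\times\mathrm{SL}_{2n-2k}&\mathrm{Sp}_{2n}&\mathrm{Sp}_{2k}\times\mathrm{Sp}_{2n-2k}\\
\mathrm{Spin}_{2n+2}&\{1\}&\mathrm{Spin}_{2n}&\mathrm{Spin}_{2n+1}&\mathrm{Spin}_{2n}\\
E_6&\{1\}&\mathrm{Spin}_{10}&F_4&\mathrm{Spin}_9
\end{array}
\]
In the second row $\sigma$ fixes the first node and $\sigma_J$ is trivial. In each row, $K_L$ is conjugate in $G$ to the usual symmetric subgroup of $K$ of that type. We write $Z^L_\eta$ and $\nu_L(\eta)$ for the modules and weights of Section~\ref{sec:pinned} attached to $(L,\sigma_J)$.

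\begin{lemma}\label{lem:unit}
In each of these cases, $R(B_{\nu(0)})$ is connected, of highest weight $\nu_L(0)$.
\end{lemma}

\begin{proof}
The roots of $G$ fixed by $\sigma$ and the roots of $L$ fixed by $\sigma_J$ form $W$-conjugate subsystems, of types $A_1^n$, $D_n$ and $D_4$ in the three rows. Let $\delta$ be half the sum of the positive roots of the second subsystem. It is $W$-conjugate to $\nu(0)$, and it restricts to $\nu_L(0)$. So $B_{\nu(0)}$ has a unique element of weight $\delta$, and this element is highest in its $J$-component. The image of that $J$-component under the involution has highest weight $-\tau w_0^J\delta=\delta$. Hence this $J$-component is preserved.

It remains to show that at most one $J$-component is preserved. Take $N$ large, and let $B_\lambda$ be the crystal whose lowest element $b$ has weight $-N\sum_{i\notin J}\omega_i$. In $B_\lambda^\dagger$ the element $b$ is highest, of the opposite weight. The map
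\[
B_{\nu(0)}\to B_\lambda^\dagger\otimes B_{\nu(0)}\otimes B_\lambda,\qquad c\mapsto b\otimes c\otimes b,
\]
preserves weights, and commutes with the involutions and with $e_i,f_i$ for $i\in J$. So it sends each $J$-component of $R(B_{\nu(0)})$ into a symmetric component. If $c$ is highest in its $J$-component, then $b\otimes c$ is a highest element by (C1). Therefore different $J$-components are sent into different components.

By (C3), the component containing such an element $b\otimes c\otimes b$ has highest weight conjugate to $\wt(c)$, hence of norm at most $\|\nu(0)\|$. By Theorem~\ref{thm:main}, a symmetric component has highest weight $\nu(\mu)$ for some $\mu$, and $\|\nu(\mu)\|>\|\nu(0)\|$ unless $\mu=0$. By Corollary~\ref{cor:pinned}, the number of $J$-components of $R(B_{\nu(0)})$ is thus at most $\dim V_\lambda^K$. This is at most one, because $K$ is a symmetric subgroup.
\end{proof}

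\begin{theorem}\label{thm:levi}
Let $(K,K_L)$ be one of the pairs in the table. The multiplicity of $Z_\eta^L$ in the restriction of $Z_\mu$ to $K_L$ is the number of $J$-components of $B_{\nu(\mu)}$ which have highest weight $\nu_L(\eta)$ for $L$ and are preserved by the involution of $B_{\nu(\mu)}$.
\end{theorem}

\begin{proof}
Identify the class of $B_{\nu(\mu)}$ with the character of $Z_\mu$, and do the same for $L$. By Corollary~\ref{cor:pinned}, the class of $B_{\nu(0)}\act B_\lambda$ is then $V_\lambda|_K$. By Lemmas~\ref{lem:res} and~\ref{lem:unit}, its image under $R$ is $B_{\nu_L(0)}\act B_\lambda|_L$. By Corollary~\ref{cor:pinned} for $L$, the class of this crystal is $V_\lambda|_{K_L}$. So $R$ agrees with restriction on the characters $V_\lambda|_K$. These span the character ring of $K$, since $V_\lambda|_K$ is the sum of $Z_{\pi(\lambda)}$ and modules of smaller highest weight, and every dominant weight of $K$ is of the form $\pi(\lambda)$.
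\end{proof}

\section{Fiber Functors}\label{sec:fiber}

In this section $\g$ is again arbitrary. A \emph{fiber functor} is a $\Bbbk$-linear strong monoidal functor $U$ from $\g\Crys$ to finite-dimensional vector spaces. We say that $U$ has \emph{subexponential growth} if $\log\dim U(B_\lambda)=o(\|\lambda\|)$. This holds in particular if $\dim U(B)=|B|$ for all $B$. The families of fiber functors for $\mathfrak{sl}_2$ constructed in \cite{AS} with $\dim U(B_1)>2$ show that the next theorem needs such a hypothesis.

For a bicharacter $\chi:\Lambda\times\Lambda\to\Bbbk^\times$, let $U_\chi(B)=\Bbbk B$, with the monoidal structure
\[
\Bbbk B\otimes\Bbbk B'\to\Bbbk(B\otimes B'),\qquad b\otimes b'\mapsto\chi(\wt\,b,\wt\,b')\;b\otimes b'.
\]
The \emph{commutator} of $\chi$ is the alternating bicharacter $\chi(\lambda,\mu)/\chi(\mu,\lambda)$.

\begin{theorem}\label{thm:fiber}
Every fiber functor of subexponential growth is isomorphic to some $U_\chi$. A monoidal transformation $U_\chi\to U_{\chi'}$ exists if and only if $\chi$ and $\chi'$ have the same commutator. All such transformations are invertible, and $\on{Aut}(U_\chi)=\on{Hom}(\Lambda,\Bbbk^\times)$.
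\end{theorem}

\begin{proof}
Let $U$ have subexponential growth. We suppress its monoidal structure maps. The crystal $B^{\otimes n}$ has at most $|B|^n$ components, with highest weights of norm $O(n)$. So $(\dim U(B))^n\leq|B|^ne^{o(n)}$, and hence $\dim U(B)\leq|B|$.

\textit{Highest lines.} Let $T_\lambda$ be the space of those $y\in U(B_\lambda)$ such that, for every $\mu$, the subspace $U(B_\mu)\otimes y$ lies in the image of the Cartan component. Let $g:B_0\to B_\lambda\otimes B$ be any morphism. By (C1) and (C2), the morphism $\on{id}_{B_\mu}\otimes g$ factors through $B_{\mu+\lambda}\otimes B$. Therefore
\begin{equation}\label{eq:inv}
U(g)(1)\in T_\lambda\otimes U(B).
\end{equation}
The inclusion $g_\lambda:B_0\to B_\lambda\otimes B_{-w_0\lambda}$ is split, so $U(g_\lambda)\neq0$ and $T_\lambda\neq0$. By definition, $T_\lambda\otimes T_\mu$ lies in the image of $T_{\lambda+\mu}$. So $(\dim T_\lambda)^n\leq\dim U(B_{n\lambda})$ for all $n$, and $T_\lambda$ is a line.

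Choose spanning vectors $z_{\omega_i}\in T_{\omega_i}$, and define $z_\lambda\in T_\lambda$ as their product in a fixed order. The $z_{\omega_i}$ commute up to scalars. Hence, under the Cartan embedding, $z_\lambda\otimes z_\mu=\chi(\lambda,\mu)z_{\lambda+\mu}$ for a bicharacter $\chi$ of $\Lambda$.

\textit{A basis.} Let $b\in B$ have weight $\mu$, and let $\lambda$ be so large that $b_\lambda\otimes b$ is highest. Let $i_{\lambda,b}:B_{\lambda+\mu}\to B_\lambda\otimes B$ be the inclusion of its component. The vector $U(g_{\lambda+\mu})(1)$ is a non-zero pure tensor with first factor $z_{\lambda+\mu}$. Applying \eqref{eq:inv} to $(i_{\lambda,b}\otimes\on{id})\circ g_{\lambda+\mu}$, we find a vector $y_b\in U(B)$ with
\begin{equation}\label{eq:basis}
\chi(\lambda,\mu)\,U(i_{\lambda,b})(z_{\lambda+\mu})=z_\lambda\otimes y_b.
\end{equation}
It does not depend on $\lambda$. To see this, factor the inclusion of the component of $b_{\lambda'}\otimes b_\lambda\otimes b$ through $i_{\lambda'+\lambda,b}$ and through $\on{id}\otimes i_{\lambda,b}$, and use
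\[
\chi(\lambda',\lambda)\chi(\lambda'+\lambda,\mu)=\chi(\lambda',\lambda+\mu)\chi(\lambda,\mu).
\]
For fixed large $\lambda$, the vectors \eqref{eq:basis} are non-zero and lie in different summands of $U(B_\lambda\otimes B)$. So the $y_b$ are linearly independent, and they form a basis since $\dim U(B)\leq|B|$.

The map $b\mapsto y_b$ is natural in $B$ by construction. The identity
\[
i_{\lambda,b\otimes b'}=(i_{\lambda,b}\otimes\on{id})\circ i_{\lambda+\mu,b'}
\]
gives $y_b\otimes y_{b'}=\chi(\wt\,b,\wt\,b')\,y_{b\otimes b'}$. Thus $U\cong U_\chi$.

\textit{Morphisms.} A monoidal transformation $\gamma:U_\chi\to U_{\chi'}$ is compatible with $g_\lambda$, so $\gamma(b_\lambda)=t(\lambda)b_\lambda$ with $t(\lambda)\neq0$. Compatibility with Cartan embeddings gives
\[
t(\lambda+\mu)\chi(\lambda,\mu)=t(\lambda)t(\mu)\chi'(\lambda,\mu),
\]
so the commutators agree. Compatibility with $i_{\lambda,b}$ shows that $\gamma(b)$ is a non-zero multiple of $b$. If $\chi=\chi'$, then $t$ extends to a character of $\Lambda$ and this multiple is $t(\wt\,b)$. Every character gives an automorphism in this way. Finally, if the commutators agree, then $\chi/\chi'$ is a symmetric cocycle on a free abelian group, hence a coboundary, and $U_\chi\cong U_{\chi'}$.
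\end{proof}

\begin{remark}
Neshveyev and Yamashita (\cite{NY}) obtained an answer of the same form for unitary dimension-preserving fiber functors at $0<q<1$. Without unitarity, quantum groups have further twists (\cite{ESS}). Theorem~\ref{thm:fiber} needs no unitarity and holds over any field.
\end{remark}

Let $H$ be a connected reductive group, with weight lattice $\Lambda_H$ and simple roots $\beta_j$, and let $H\Crys$ be its category of crystals.

\begin{theorem}\label{thm:functors}
Let $F:\g\Crys\to H\Crys$ be a $\Bbbk$-linear strong monoidal functor with $|F(B)|=|B|$ for all $B$. Then there are a homomorphism $p:\Lambda\to\Lambda_H$, a subset $J\subseteq I$, and an injection $i\mapsto j(i)$ from $J$ to the nodes of $H$, such that
\[
p(\alpha_i)=\beta_{j(i)},\qquad\beta_{j(i)}^\vee\circ p=\alpha_i^\vee\qquad(i\in J),
\]
and $\beta_j^\vee\circ p=0$ for all other $j$. The crystal $F(B)$ is isomorphic to the one obtained from $B$ by deleting the edges with colors outside $J$ and applying $p$ to the weights.
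\end{theorem}

\begin{proof}
Let $U$ be the composite of $F$ with the forgetful functor, and keep the notation of the previous proof. The functor $U$ is graded by $\Lambda_H$, and the lines $T_\lambda$ are homogeneous. Their degrees define a homomorphism $p$, and $y_b$ has degree $p(\wt\,b)$. By (C1) for $H$, applied to $F(g_\lambda)$, the vector $z_\lambda$ is a linear combination of highest elements of $F(B_\lambda)$. In particular, $p(\lambda)$ is dominant for $\lambda\in\Lambda_+$.

Fix a node $j$ of $H$, and write $h=\beta_j^\vee\circ p=\sum_im_i\alpha_i^\vee$, where $m_i\geq0$. Let $f$ be the linear extension of the Kashiwara operator $f_j$ of $H$. It commutes with the images of all morphisms of $\g\Crys$. By the tensor product rule,
\[
f(z_\lambda\otimes z_\mu)=f(z_\lambda)\otimes z_\mu\neq0\ \text{ if }h(\lambda)>0,\qquad f(z_\lambda\otimes y)=z_\lambda\otimes f(y)\ \text{ if }h(\lambda)=0.
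\]

Suppose that $m_i>0$ and $m_{i'}>0$ with $i\neq i'$. Let $A$ and $A'$ be the subsets of $B_{\omega_i+\omega_{i'}}$ corresponding to $B_{\omega_i}\otimes b_{\omega_{i'}}$ and $B_{\omega_{i'}}\otimes b_{\omega_i}$. By the first formula, $f(z_{\omega_i+\omega_{i'}})$ is a non-zero combination of the $y_b$ with $b\in A\cap A'$. It is not a multiple of $z_{\omega_i+\omega_{i'}}$, since it has a different degree. Both sets are closed under the raising operators, so $A\cap A'$ contains an element $f_l(b_{\omega_i+\omega_{i'}})$. But such an element lies in $A$ only if $l=i$, and in $A'$ only if $l=i'$. This is a contradiction. Hence $h=0$, or $h=m_i\alpha_i^\vee$ for a single $i$.

In the latter case, let $\lambda=N\sum_{i'\neq i}\omega_{i'}$ with $N$ large. By (C1), two elements $b_\lambda\otimes b$ and $b_\lambda\otimes b'$ of $B_\lambda\otimes B_{\omega_i}$ lie in the same component exactly when $b$ and $b'$ lie on the same $i$-string. By the second formula, $f$ therefore preserves the span of each $i$-string in $U(B_{\omega_i})$. So $f(z_{\omega_i})$ is a non-zero multiple of $y_{f_i(b_{\omega_i})}$. Comparing degrees gives $p(\alpha_i)=\beta_j$, and then $2m_i=h(\alpha_i)=2$.

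This defines $J$ and the injection. The crystal described in the statement is then a crystal for $H$, and it has the same character as $F(B)$. So the two are isomorphic.
\end{proof}

Thus monoidal functors of crystals give only the branching rules for Levi subgroups, while the module categories $\Mir_\sigma$ also give those of Section~\ref{sec:branching}.

\end{document}
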